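\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[table]{xcolor}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}\newcommand{\kol}{\kappa^{\mathsf{OL}}}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\norm}[1]{\lVert #1\rVert}\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}
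\newcommand{\bZ}{\mathbf Z}\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}\newcommand{\be}{\mathbf e}\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\poly}{poly}\DeclareMathOperator{\conv}{conv}\DeclareMathOperator{\tr}{tr}

\title{Tight Bounds for High-Dimensional Geometric Streaming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polynomial space streaming algorithms for convex hulls, width and related problems rest on the $\ell_\infty$ subspace sketch: given the rows of an $n\times d$ matrix $\bA$ in one pass, approximate $\norm{\bA\bx}_\infty$ for every $\bx$. For integer entries bounded by $\poly(n)$, the best known distortion is $O(\sqrt{d\log n})$, due to Woodruff and Yasuda \cite{WY22} (FOCS 2022), whereas $\sqrt d$ is possible offline.

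We close this gap. We give a deterministic polynomial time algorithm with distortion $O(\sqrt d)$ and $O(d^2\log n)$ bits of space. Both bounds are optimal up to constant factors when $d^4\le n\le 2^{\poly(d)}$. We also give an online coreset with distortion $(1+\eps)\sqrt d$ on every real input, however long or ill-conditioned, and we determine the optimal size of an online coreset for every distortion $\Delta\ge2\sqrt d$. For $\ell_p$ with $p>2$, we obtain the offline distortion $O(d^{1/2-1/p})$ in $O(d^2\log n)$ bits.

Our sketch is not an ellipsoid, and it cannot be one. We show that every one-pass polynomial space algorithm which outputs an ellipsoid has distortion $\Omega(\min\{d,\sqrt{d\log n}\})$, and that this is tight. Thus the logarithmic loss in streaming ellipsoidal rounding is inherent, while the same loss for symmetric convex hulls is not.
\end{abstract}

\section{Introduction}

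Many geometric questions about points $\ba_1,\dots,\ba_n\in\R^d$ are questions about the function $\bx\mapsto\norm{\bA\bx}_\infty$, where $\bA$ has the points as its rows. In low dimensions, $\eps$-kernels \cite{AHV04} approximate this function in a stream to within $1+\eps$, using $\eps^{-\Theta(d)}$ space. In high dimensions, polynomial space forces a distortion that is polynomial in $d$ \cite{AS15}. The natural target is then $\sqrt d$, which John's theorem \cite{Joh48} provides offline.

Woodruff and Yasuda \cite{WY22} came within a $\sqrt{\log n}$ factor of this target in one pass. Their main theorem is a coreset of $O(d\log n)$ rows with distortion $O(\sqrt{d\log n})$. Independently, Makarychev, Manoj and Ovsiankin \cite{MMO22} obtained an ellipsoid with distortion $O(\sqrt{d\log\kappa})$ for point sets of aspect ratio $\kappa$. These results have since been extended to asymmetric polytopes \cite{MMO24} and to nearly low rank data \cite{EKMWZ24}, again with logarithmic losses. The offline distortion is known to be attainable with $O(\log(n/d))$ passes \cite{WY24}. To our knowledge, it has remained open whether one pass suffices.

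\subsection{Our Contributions}

We show that one pass suffices for coresets and for sketches, and that it does not suffice for ellipsoids. Table~\ref{tab} summarizes the results. We work in the two models of \cite{WY22}.

\begin{Definition}[Subspace Sketch]
A function $\cQ:\R^d\to\R$ is an \emph{$\ell_p$ subspace sketch} of $\bA$ with distortion $\Delta$ if
\[
\text{for all }\bx\in\R^d,\qquad \norm{\bA\bx}_p\le\cQ(\bx)\le\Delta\norm{\bA\bx}_p .
\]
In the \emph{streaming model}, $\bA$ has integer entries bounded by $\poly(n)$, its rows are read once, and we count bits of memory. In the \emph{online coreset model}, $\bA$ is real, and each row is irrevocably stored (possibly with a weight) or discarded when it arrives. The sketch depends only on the stored weighted rows, and we count these rows.
\end{Definition}

Online bounds involve the online condition number $\kol=\norm{\bA}_2\max_i\norm{\bA_i^-}_2$, where $\bA_i$ consists of the first $i$ rows and $\bA_i^-$ is its pseudoinverse.

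\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Problem & Distortion & Space & \\
\midrule
$\ell_\infty$ sketch & $O(\sqrt{d\log n})$ & $d^2\log n$ bits & \cite{WY22}\\
\rowcolor{blue!15} & $O(\sqrt d)$ & $d^2\log n$ bits & Theorem \ref{thm:sketch}\\
$\ell_\infty$ coreset, streaming & $O(\sqrt{d\log n})$ & $d\log n$ rows & \cite{WY22}\\
\rowcolor{blue!15} & $(1+\eps)\sqrt d$ & $\eps^{-2}d\log n$ rows & Theorem \ref{thm:coreset}\\
$\ell_\infty$ coreset, online & $O(\sqrt{d\log(n\kol)})$ & $d\log(n\kol)$ rows & \cite{WY22}\\
\rowcolor{blue!15} & $(1+\eps)\sqrt d$ & $\eps^{-2}d\log(2\kol)$ rows & Theorem \ref{thm:coreset}\\
$\ell_p$ sketch & $O((d\log n)^{1/2-1/p})$ & $d^2\log n$ bits & \cite{WY22}\\
\rowcolor{blue!15} & $O(d^{1/2-1/p})$ & $d^2\log n$ bits & Theorem \ref{thm:sketch}\\
$\ell_p$ sketch, $2<q<p$ & $O(d^{(1-q/p)/2}\log n)$ & $d^{q/2+1}\poly\log n$ bits & \cite{WY22}\\
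\rowcolor{blue!15} & $O(d^{(1-q/p)/2})$ & $d^{q/2+1}\poly\log n$ bits & Theorem \ref{thm:tradeoff}\\
Ellipsoid & $O(\sqrt{d\log n})$ & $d^2\log n$ bits & \cite{WY22}\\
\rowcolor{blue!15} & $\Theta(\min\{d,\sqrt{d\log n}\})$ & $\poly(d)$ bits & Section \ref{sec:ellipsoid}\\
\bottomrule
\end{tabular}
\caption{One-pass bounds, with constant factors in the space omitted. Shaded rows are new. In the last row, $n$ lies between a large enough polynomial in $d$ and $2^{\poly(d)}$.}
\label{tab}
\end{table}

\subsubsection{Online Coresets and Streaming Sketches}

Our first result removes all dependence on $n$ and $\kol$ from the distortion in the main theorem of \cite{WY22}, with no asymptotic increase in the number of rows.

\begin{Theorem}[Informal Restatement of Theorems \ref{thm:coreset} and \ref{thm:online-lb}]
For $\eps\in(0,1]$, a deterministic online algorithm selects $S\subseteq[n]$ such that
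\[
\text{for all }\bx\in\R^d,\qquad \norm{\bA|_S\bx}_\infty\le\norm{\bA\bx}_\infty\le(1+\eps)\sqrt d\,\norm{\bA|_S\bx}_\infty ,
\]
where
\begin{itemize}
\item $|S|=O(\eps^{-2}d\log n)$ in the streaming model;
\item $|S|=O(\eps^{-2}d\log(2\kol))$ in the online coreset model.
\end{itemize}
For every distortion $\Delta\ge2\sqrt d$, the optimal online coreset size is $\Theta\bigl(d+\frac{d\log\kol}{\log(\Delta/\sqrt d)}\bigr)$.
\end{Theorem}

For constant $\eps$, this coreset occupies $O(d^2\log^2n)$ bits. The algorithm of \cite{WY22} can save a $\log n$ factor by keeping a Gram matrix in place of its rows. We reach the same space with the optimal distortion.

\begin{Theorem}[Informal Restatement of Theorem \ref{thm:sketch}]
For $2<p\le\infty$, a deterministic one-pass algorithm computes an $\ell_p$ subspace sketch with distortion $O(d^{1/2-1/p})$, using $O(d^2\log n)$ bits and $\poly(d,\log n)$ time per row.
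\end{Theorem}

Any finite distortion requires $\Omega(d^2\log n)$ bits (Lemma~\ref{lem:space-lb}). For $p=\infty$, every constant $k$ and $n\ge d^{k+1}$, a sketch of $d^k$ bits has distortion $\Omega(\sqrt d)$, even offline \cite{LWW21,WY22}. So for $p=\infty$ and $d^4\le n\le2^{\poly(d)}$, neither bound can be improved. For finite $p$, our distortion is within a constant of that of the offline Lewis ellipsoid \cite{Lew78}.

\subsubsection{A Separation Between Sketches and Ellipsoids}

An \emph{ellipsoidal sketch} is an $\ell_\infty$ subspace sketch of the form $\cQ(\bx)=\sqrt{\bx^\top\bM\bx}$. Equivalently, it is an ellipsoid $E$ with $E/\Delta\subseteq\conv\{\pm\ba_i\}\subseteq E$. Offline, this restriction costs only a constant factor. In one pass it costs more.

\begin{Theorem}[Informal Restatement of Theorem \ref{thm:ellipsoid-lb}]
For constant $k$ and $n\ge d^{k+2}$, every randomized one-pass algorithm with $d^k$ bits of space which outputs an ellipsoidal sketch has distortion $\Omega(\min\{d,\sqrt{d\log n}\})$.
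\end{Theorem}

The work of \cite{MMO24} asks whether streaming ellipsoidal rounding must depend on the aspect ratio. It proves that \emph{monotone} algorithms must on asymmetric polytopes; these are algorithms whose ellipsoids evolve in a restricted way. Our bound holds for all algorithms, already on symmetric polytopes.

\subsection{Techniques}

\paragraph{Strawman Solutions.}
The algorithm of \cite{WY22} stores a row when its leverage score with respect to the stored rows is at least $1$. This gives distortion $\sqrt{|S|}$. One might try to store only $O(d)$ rows, but Theorem~\ref{thm:online-lb} rules this out online. One might instead reweight the stored rows so that their Gram matrix fits the input more tightly, but this gives an ellipsoidal sketch, which Theorem~\ref{thm:ellipsoid-lb} rules out. Merge-and-reduce with John ellipsoids is no better, since its guarantee loses $\sqrt d$ at every level.

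\paragraph{Our Approach.}
A discarded row need not be covered by the \emph{final} ellipsoid. It is enough that it was covered on arrival by \emph{some} ellipsoid lying in $O(\sqrt d)$ times the hull of the stored rows, because that hull only grows. We may therefore let the ellipsoid forget. We give successive stored rows geometrically increasing weights, so that most of the weight is on the last $O(d)$ of them. Forgetting shrinks the normalized determinant by a constant factor per stored row, and we store a row only if it more than repays this loss.

\paragraph{Compressing the History.}
Without the stored rows, we must remember $O(\log n)$ past ellipsoids, which naively takes $O(d^2\log^2n)$ bits. After rescaling, their matrices form an increasing chain $\bI\preceq\bH_1\preceq\dots\preceq\bH_T$. We track any such chain to within a constant factor by $O(\log\det\bH_T)$ moves. Each move doubles or halves an ellipsoid along a direction described by $O(d)$ bits. The whole history then takes no more space, up to a constant, than one exact Gram matrix.

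\paragraph{The Lower Bound.}
After reading many nearly orthogonal points, an algorithm is uncertain by a $\sqrt d$ factor about the extent of the input in a hidden direction. We create $T$ such uncertainties in sequence, at scales $2,4,\dots,2^T$. Each block is sheared so that it vanishes on the queries for all earlier blocks. The algorithm must overestimate on most of the $T$ queries, although every signed sum of the queries has a small true value. A quadratic form obeys the parallelogram law, so it loses a further $\sqrt T$ on some signed sum.

\subsection{Related Work}

Determinant potentials for online row selection come from \cite{CMP20}, and the use of integer Gram determinants to avoid condition numbers comes from \cite{WY22}. The update in Algorithm~\ref{alg:coreset} and its determinant gain are those of the Frank--Wolfe method for enclosing ellipsoids \cite{Kha96,KY05}, which rescans the input at each step. Our observation is that no rescanning is needed if one wants the hull rather than the ellipsoid. Offline, $O(d)$ rows suffice for distortion $O(\sqrt d)$; see \cite{BMV23}.

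The weights in Algorithm~\ref{alg:epochs} are a discounted form of the online Lewis weights of \cite{WY22,WY23}, and epochs triggered by determinant growth are familiar from linear bandits \cite{APS11}. Saving space by quantizing relative to a preconditioner appears in \cite{CWWZ25,WWXZ26}, where it gives $(1+\eps)$-approximate embeddings in $\tilde O(d^{p/2+1}/\eps^2)$ words for finite $p>2$. Our moves are Shor's space dilations \cite{Sho70}, and we analyze them with the S-divergence \cite{Sra16}. A single block of our ellipsoid lower bound is the hard instance of \cite{LWW21,WY22}.

\section{Preliminaries}

\subsection{Notation}

We assume $n\ge d\ge2$ and $\bA\ne0$. Rows are written as column vectors $\ba_i$, and $\bA|_S$ is the submatrix with rows in $S$. We repeatedly use two facts about $\bQ\succ0$: the identity $\det(\bQ+w\bc\bc^\top)=(1+w\,\bc^\top\bQ^{-1}\bc)\det\bQ$, and the Cauchy--Schwarz inequality $\ip{\bc,\by}^2\le(\bc^\top\bQ^{-1}\bc)(\by^\top\bQ\by)$.

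\subsection{Online Coordinates}

The following change of basis lets us avoid singular matrices. Call $\ba_i$ a \emph{pivot} if it is outside the span of the earlier rows. Let $\bb_1,\dots,\bb_r$ be the pivots in order, and let $\bB\in\R^{r\times d}$ have them as rows. Write $\ba_i=\sum_{k\le r}\bc_i(k)\bb_k$, and pad the coefficients with zeros to get $\bc_i\in\R^d$. The vector $\bc_i$ is determined by $\ba_i$ and the pivots among the first $i$ rows, so it is available when $\ba_i$ arrives. For a query $\bx$, we always let $\by\in\R^d$ denote $\bB\bx$ padded with zeros. Then
\begin{equation}\label{eq:coords}
\ip{\bc_i,\by}=\ip{\ba_i,\bx}\qquad\text{and}\qquad\norm{\by}_p\le\norm{\bA\bx}_p .
\end{equation}

\begin{Lemma}\label{lem:det}
Let $\rho=\max_i\norm{\ba_i}_2/\det(\bB\bB^\top)^{1/(2r)}$. Then $1\le\rho\le\kol$, and $\rho\le\poly(n)$ in the streaming model. For any $w_1,\dots,w_n\ge0$ and $W=d+\sum_iw_i$,
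\[
\det\Bigl(\bI+\sum_iw_i\bc_i\bc_i^\top\Bigr)\le(e\rho^2W/d)^d .
\]
\end{Lemma}
\begin{proof}
The pivots span the volume $V=\det(\bB\bB^\top)^{1/2}=\prod_k\norm{\bb_k^\perp}_2$, where $\bb_k^\perp$ is the component of $\bb_k$ orthogonal to the earlier rows. Hence $\rho\ge1$. If $\bb_k=\ba_i$, then $\bb_k^\perp$ is in the row span of $\bA_i$ and $\norm{\bA_i\bb_k^\perp}_2=\norm{\bb_k^\perp}_2^2$. So $\norm{\bb_k^\perp}_2\ge\norm{\bA_i^-}_2^{-1}$, which gives $\rho\le\kol$. For integer input, $V^2$ is a positive integer, so $\rho\le\max_i\norm{\ba_i}_2$.

Take any $d$ independent vectors from the list $\be_1,\dots,\be_d,\bc_1,\dots,\bc_n$. They must include $\be_{r+1},\dots,\be_d$. The other $r$ are coordinate vectors of rows of $\bA$, since $\be_k$ represents $\bb_k$ for $k\le r$. The absolute determinant of the $d$ vectors is the volume spanned by these $r$ rows divided by $V$. By Hadamard's inequality, it is at most $\rho^r\le\rho^d$. By Cauchy--Binet, the determinant in the statement is at most $\rho^{2d}$ times the $d$th elementary symmetric polynomial of the $d+n$ weights $1,\dots,1,w_1,\dots,w_n$. That polynomial is at most $W^d/d!\le(eW/d)^d$.
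\end{proof}

\subsection{Streaming Algorithms}

\subsubsection{Exact Linear Algebra in Small Space}

Our bit bounds include working memory. An explicit inverse matrix may be too large to store, so we use the following standard fact.

\begin{Lemma}\label{lem:workspace}
Consider a computation on a read-only input of $m\ge d$ bits, with a constant number of stages. Each stage applies one of the following to every item of a list: rational arithmetic (including iterated sums and products), comparison, rounding, or an iterated product, determinant or inverse of rational matrices of dimension at most $d$. Such a computation can be done exactly in $\poly(m)$ time with $O(d^2\log m)$ bits of working memory.
\end{Lemma}
\begin{proof}
The scalar operations, and conversion from Chinese remainder representation to binary, are in logarithmic space \cite{CDL01,HAB02}. For matrix products and determinants, clear denominators, so that the answer consists of integers with $\poly(m)$ bits. Compute it modulo each of the first $\poly(m)$ primes, using $O(d^2\log m)$ bits, and convert to binary. Inverses are ratios of determinants. To compose stages, recompute each bit of an intermediate result when it is needed. For a constant number of stages, this keeps the time polynomial and adds the space bounds.
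\end{proof}

\subsubsection{\textsf{INDEX} and Codes}

In \textsf{INDEX}, Alice holds a uniformly random $U\subseteq[K]$, and Bob holds an independent uniformly random $i\in[K]$. They share randomness. After one message from Alice, Bob must decide whether $i\in U$.

\begin{Lemma}[see \cite{KNR99}]\label{lem:index}
A protocol for \textsf{INDEX} with success probability at least $3/5$ sends more than $K/50$ bits.
\end{Lemma}

The constant follows from Fano's inequality: the message carries at least $(1-H_2(3/5))K>K/50$ bits of information about $U$, where $H_2$ is the binary entropy.

\begin{Lemma}[Carlitz--Uchiyama bound, see Chapter 9 of \cite{MS77}]\label{lem:code}
Let $m$ be a power of $2$ and let $\ell\ge2$ be an integer with $2\ell-2<\sqrt m$. There is a set of $m^\ell$ vectors in $\{\pm1\}^m$ whose pairwise inner products are at most $(2\ell-2)\sqrt m$ in absolute value.
\end{Lemma}

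\begin{Lemma}[Kerdock bases \cite{CCKS97}]\label{lem:mub}
Let $m\ge4$ be a power of $4$. There are $m/2+1$ orthonormal bases of $\R^m$ such that vectors from different bases have inner product $\pm1/\sqrt m$.
\end{Lemma}

\section{Online Coresets for \texorpdfstring{$\ell_\infty$}{l-infinity} Subspace Sketch}

\subsection{Upper Bound: \texorpdfstring{$(1+\eps)\sqrt d$}{(1+eps) sqrt d} Distortion}

\begin{algorithm}[ht]
\caption{Online $\ell_\infty$ Coreset with Forgetting}\label{alg:coreset}
\textbf{input:} rows of $\bA\in\R^{n\times d}$, parameter $\gamma>1$.\\
\textbf{output:} coreset $S\subseteq[n]$.
\begin{algorithmic}[1]
\State $S\gets\varnothing$, $\bQ\gets\bI$, $W\gets d$, $\eta\gets(1-1/\gamma)/d$
\For{$i\in[n]$}
  \If{$\ba_i$ is a pivot}
    \State $S\gets S\cup\{i\}$
  \ElsIf{$\bc_i^\top\bQ^{-1}\bc_i>\gamma d/W$}
    \State $w\gets$ the integer power of $2$ in $(\eta W/2,\eta W]$
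    \State $S\gets S\cup\{i\}$, \ $\bQ\gets\bQ+w\bc_i\bc_i^\top$, \ $W\gets W+w$
  \EndIf
\EndFor
\State \Return $S$
\end{algorithmic}
\end{algorithm}

\begin{Theorem}\label{thm:coreset}
Let $\varphi(\gamma)=\ln\gamma-1+1/\gamma>0$, and let $\rho$ be as in Lemma~\ref{lem:det}. The output of Algorithm~\ref{alg:coreset} satisfies:
\begin{itemize}
\item $\norm{\bA|_S\bx}_\infty\le\norm{\bA\bx}_\infty\le\sqrt{\gamma d}\,\norm{\bA|_S\bx}_\infty$ for all $\bx\in\R^d$;
\item $|S|\le d+2d\ln(e\rho^2)/\varphi(\gamma)$.
\end{itemize}
The algorithm needs $O(d^2)$ arithmetic operations per row. In the streaming model with a fixed rational $\gamma$, it can be implemented in polynomial time and $O(d^2\log^2n)$ bits.
\end{Theorem}
\begin{proof}
We begin with the distortion. All pivots are in $S$, so every entry of $\by$ is zero or an entry of $\bA|_S\bx$. By \eqref{eq:coords}, at every step $\by^\top\bQ\by/W$ is a convex combination of zeros and squared entries of $\bA|_S\bx$. If $\ba_i$ is discarded, then with the values of $\bQ$ and $W$ at that step,
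\[
\ip{\ba_i,\bx}^2\le(\bc_i^\top\bQ^{-1}\bc_i)(\by^\top\bQ\by)\le\gamma d\,\frac{\by^\top\bQ\by}{W}\le\gamma d\,\norm{\bA|_S\bx}_\infty^2 .
\]

To bound $|S|$, consider $\det(d\bQ/W)$. It starts at $1$, and by Lemma~\ref{lem:det} it never exceeds $(e\rho^2)^d$. When a row other than a pivot is stored, put $t=dw/W$. Then $t\in(t_*/2,t_*]$ for $t_*=1-1/\gamma$, and the determinant is multiplied by
\[
\frac{1+w\,\bc_i^\top\bQ^{-1}\bc_i}{(1+w/W)^d}\ge(1+\gamma t)e^{-t}.
\]
The function $\ln(1+\gamma t)-t$ is concave, vanishes at $0$, and equals $\varphi(\gamma)$ at $t_*$. So the factor is at least $e^{\varphi(\gamma)/2}$. There are at most $d$ pivots, and the bound on $|S|$ follows.

For the operation count, maintain a Gram--Schmidt factorization of the pivots, and maintain $\bQ^{-1}$ by rank one updates. In the streaming model, $|S|=O(d\log n)$ and $W\le d(1+1/d)^{|S|}\le\poly(n)$. Thus each weight takes $O(\log n)$ bits. We keep only the stored rows and their weights, and evaluate the tests by Lemma~\ref{lem:workspace}.
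\end{proof}

For $\gamma=(1+\eps)^2$ with $\eps\le1$ we have $\varphi(\gamma)=\Theta(\eps^2)$. For $\gamma=\Delta^2/d\ge4$ we have $\varphi(\gamma)=\Theta(\log(\Delta/\sqrt d))$. With the bounds on $\rho$, these give the sizes stated in the introduction.

\subsection{Lower Bound}

The bound $\Omega(d\log\kol/\log\Delta)$ is proved in \cite{WY22} with scaled copies of one basis. Changing the basis between copies makes it tight. Below, the sketch of a randomized algorithm may also depend on its coins.

\begin{Theorem}\label{thm:online-lb}
Let $d\ge4$, $\Delta\ge2\sqrt d$ and $\kappa\ge2$. There is a matrix $\bA$ with $\kol\le\kappa$ with the following property. Suppose that for each $i$, an online coreset algorithm has distortion $\Delta$ for $\bA_i$ after reading $i$ rows, with probability at least $2/3$. Then it stores $\Omega\bigl(d+\frac{d\log\kappa}{\log(\Delta/\sqrt d)}\bigr)$ rows in expectation.
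\end{Theorem}
\begin{proof}
Let $m\in(d/4,d]$ be a power of $4$, and work in $\R^m\subseteq\R^d$. Set $M=2\Delta/\sqrt m\ge4$ and $T=\lfloor\log_M(\kappa/2)\rfloor$. For $t=0,\dots,T$, block $t$ of the stream is basis number $t\bmod(m/2+1)$ of Lemma~\ref{lem:mub}, scaled by $M^t$. Then $\norm{\bA}_2\le2M^T$, and every nonzero singular value of a prefix is at least $1$. So $\kol\le\kappa$.

Let $\ba_i=M^t\bv$ be a row of block $t$. Earlier rows of that block are orthogonal to $\bv$. Earlier rows from other bases have inner product at most $M^{t-1}/\sqrt m$ with $\bv$ in absolute value. For earlier copies of the same basis, the bound is $M^{t-1-m/2}\le M^{t-1}/\sqrt m$. Therefore
\[
\Delta\norm{\bA_{i-1}\bv}_\infty\le M^t/2<\norm{\bA_i\bv}_\infty ,
\]
and no sketch is valid for both $\bA_{i-1}$ and $\bA_i$. The algorithm is correct at both times with probability at least $1/3$, and in that case it stores $\ba_i$. So it stores at least $m(T+1)/3$ rows in expectation. Since $M\le4\Delta/\sqrt d$, this is the claimed bound.
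\end{proof}

\section{Streaming Subspace Sketch in Optimal Space}

In this section we work in the streaming model, with $n$ known. We fix $p\in(2,\infty]$, rational if finite. For $p=\infty$, we read $p/(p-2)$ as $1$, and $s^\infty$ as $1$ if $s=1$ and $0$ if $0\le s<1$.

\subsection{Discounted Lewis Weights}

We first approximate $\norm{\bA\bx}_p$ using $O(\log n)$ quadratic forms.

\begin{algorithm}[ht]
\caption{Discounted Lewis Quadratics}\label{alg:epochs}
\textbf{input:} rows of $\bA\in\Z^{n\times d}$, $2<p\le\infty$.\\
\textbf{output:} matrices $\bQ_1,\dots,\bQ_T$, one at a time.
\begin{algorithmic}[1]
\State $\bQ\gets\bI$, $D\gets1$, $j\gets1$
\For{$i\in[n]$}
  \State $s_i\gets\min\{1,\bc_i^\top\bQ^{-1}\bc_i\}$, \ $u_i\gets\lceil n\,s_i^{p/2-1}\rceil/n$
  \State $\bQ\gets\bQ+u_i\bc_i\bc_i^\top$
  \If{$\det\bQ\ge4^dD$ or $i=n$} \Comment{epoch $j$ ends}
    \State output $\bQ_j\gets\bQ$
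    \State $\bQ\gets\bQ/2$, \ $D\gets\det\bQ$, \ $j\gets j+1$
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

Let $I_j$ be the set of rows read in epoch $j$. For a query $\bx$ and $j\in[T]$, define
\[
h_j=\by^\top\bQ_j\by,\qquad g_j=\sum_{i\in I_j}u_i\ip{\ba_i,\bx}^2 .
\]
Then $h_j=2^{1-j}\norm{\by}_2^2+\sum_{k\le j}2^{k-j}g_k$. As a vector indexed by $j$, the second term is a sum of truncated shifts of $g$ with coefficients $1,\frac12,\frac14,\dots$. The triangle inequality in $\ell_{p/2}$ therefore gives
\begin{equation}\label{eq:young}
\norm{h}_{p/2}\le2\norm{\by}_2^2+2\norm{g}_{p/2}.
\end{equation}

\begin{Lemma}\label{lem:epochs}
The following hold for every $j\in[T]$:
\begin{enumerate}
\item[(a)] $\det\bQ_j\le n^{O(d)}$, and $T=O(\log n)$;
\item[(b)] $\norm{(u_i)_{i\in I_j}}_{p/(p-2)}\le4d^{1-2/p}$;
\item[(c)] $\ip{\ba_i,\bx}^2\le s_ih_j$ for all $i\in I_j$ and $\bx\in\R^d$.
\end{enumerate}
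\end{Lemma}
\begin{proof}
(a) Since $u_i\le1$, we have $\bQ_j\preceq\bI+\sum_i\bc_i\bc_i^\top$, and Lemma~\ref{lem:det} bounds the determinant. Put $\bQ_0=2\bI$. For $1\le j<T$, the stopping rule gives $\det\bQ_j\ge4^d\det(\bQ_{j-1}/2)=2^d\det\bQ_{j-1}$. So $2^{dT}\le\det\bQ_{T-1}\le n^{O(d)}$.

(b) Row $i$ multiplies $\det\bQ$ by at least $1+u_is_i\ge1+s_i^{p/2}\ge2^{s_i^{p/2}}$. The rows of an epoch other than the last multiply it by less than $4^d$ in total. Hence $\sum_{i\in I_j}s_i^{p/2}\le2d+1$. It follows that $(s_i^{p/2-1})_{i\in I_j}$ has $\ell_{p/(p-2)}$ norm at most $(2d+1)^{1-2/p}\le3d^{1-2/p}$. Rounding adds a vector of $\ell_1$ norm at most $1$.

(c) If $s_i<1$, apply Cauchy--Schwarz with the current $\bQ$, which satisfies $\bQ\preceq\bQ_j$. If $s_i=1$, then $u_i=1$, so $\bc_i\bc_i^\top\preceq\bQ_j$.
\end{proof}

\begin{Lemma}\label{lem:embed}
For all $\bx\in\R^d$, \ $\norm{\bA\bx}_p^2\le\norm{h}_{p/2}\le10\,d^{1-2/p}\norm{\bA\bx}_p^2$.
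\end{Lemma}
\begin{proof}
For $p=\infty$, the first inequality is immediate from Lemma~\ref{lem:epochs}(c). For $p<\infty$, that lemma gives
\[
\sum_{i\in I_j}|\ip{\ba_i,\bx}|^p\le h_j^{p/2-1}\sum_{i\in I_j}s_i^{p/2-1}\ip{\ba_i,\bx}^2\le h_j^{p/2-1}g_j\le h_j^{p/2},
\]
and we sum over $j$.

For the second inequality, H\"older's inequality and Lemma~\ref{lem:epochs}(b) give $g_j\le4d^{1-2/p}\norm{\bA|_{I_j}\bx}_p^2$. The epochs partition the rows, so $\norm{g}_{p/2}\le4d^{1-2/p}\norm{\bA\bx}_p^2$. By \eqref{eq:coords}, we also have $\norm{\by}_2^2\le d^{1-2/p}\norm{\bA\bx}_p^2$. Now apply \eqref{eq:young}.
\end{proof}

\subsection{Encoding an Increasing Chain of Matrices}

We next store a whole chain of positive definite matrices up to a constant factor. We need approximate eigenvectors with short descriptions.

\begin{Lemma}\label{lem:find}
There is a procedure $\textsc{Find}(\bZ)$, for rational symmetric $0\prec\bZ\prec\bI$, which either fails or returns a nonzero $\bz\in\Z^d$ with $\norm{\bz}_1\le201d$ and $\bz^\top\bZ\bz\ge\frac56\bz^\top\bz$. It succeeds whenever $\lambda_{\max}(\bZ)\ge9/10$, and it has the form required by Lemma~\ref{lem:workspace}.
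\end{Lemma}
\begin{proof}
Choose $k=O(\log d)$ with $d^{-1/(2k+1)}\ge0.96$. Scale each column of $\bZ^k$ by a power of $2$ so that its length lies in $[100\sqrt d,200\sqrt d)$, and round its entries to the nearest integers. Return a rounded column whose Rayleigh quotient is at least $5/6$, if there is one. Rounding moves a vector by at most $\sqrt d/2$, so each candidate is nonzero and has $\ell_1$ norm at most $201d$.

Suppose $\lambda_{\max}(\bZ)\ge9/10$, and let $\bv_l=\bZ^k\be_l$. Then
\[
\max_l\frac{\bv_l^\top\bZ\bv_l}{\bv_l^\top\bv_l}\ge\frac{\tr\bZ^{2k+1}}{\tr\bZ^{2k}}\ge\Bigl(\frac{\tr\bZ^{2k+1}}{d}\Bigr)^{1/(2k+1)}\ge0.864,
\]
where the second step is H\"older's inequality for the eigenvalues. Rounding moves the unit vector along a column by at most $2(\sqrt d/2)/(100\sqrt d)=0.01$. It thus changes the Rayleigh quotient by at most $0.02$, and $0.844>5/6$.
\end{proof}

A \emph{move} is a pair $(\bz,t)$ with $\bz\in\Z^d\setminus\{0\}$ and $t\in\{2,\frac12\}$. A list of moves represents $\bP=\bR\bR^\top$, where $\bR$ is the left-to-right product of the matrices $\bI+(t-1)\bz\bz^\top/\bz^\top\bz$. Only the list is stored.

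\begin{algorithm}[ht]
\caption{Chain Encoding}\label{alg:encode}
\textbf{input:} rational matrices $\bI=\bH_0\preceq\bH_1\preceq\dots\preceq\bH_T$, one at a time.\\
\textbf{output:} a list $\cL$ of moves and separators, initially empty.
\begin{algorithmic}[1]
\For{$j\in[T]$}
  \Loop
    \State $\bY\gets\bR^\top(\bP+\bH_j)^{-1}\bR$, for the $\bR$ and $\bP$ represented by $\cL$
    \If{$\textsc{Find}(\bY)$ returns $\bz$} append $(\bz,\frac12)$ to $\cL$
    \ElsIf{$\textsc{Find}(\bI-\bY)$ returns $\bz$} append $(\bz,2)$ to $\cL$
    \Else{} append a separator to $\cL$ and exit the inner loop
    \EndIf
  \EndLoop
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{Lemma}[Chain Encoding]\label{lem:encode}
Algorithm~\ref{alg:encode} makes $O(\log\det\bH_T)$ moves, and $\cL$ takes $O(T+d\log\det\bH_T)$ bits. The matrix $\bP_j$ represented by the moves before the $j$th separator satisfies $\frac19\bP_j\preceq\bH_j\preceq9\bP_j$.
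\end{Lemma}
\begin{proof}
We have $\bY=(\bI+\bR^{-1}\bH_j\bR^{-\top})^{-1}$, so $0\prec\bY\prec\bI$. When both calls fail, the eigenvalues of $\bY$ lie in $(\frac1{10},\frac9{10})$. Those of $\bR^{-1}\bH_j\bR^{-\top}$ then lie in $(\frac19,9)$, which is the claim about $\bP_j$.

To count the moves, define
\[
\Psi(\bP,\bH)=\frac{\det(\bP+\bH)}{\sqrt{\det\bP\det\bH}}=\prod_{l=1}^d\bigl(\lambda_l^{1/2}+\lambda_l^{-1/2}\bigr)\ge2^d,
\]
where the $\lambda_l$ are the eigenvalues of $\bP^{-1}\bH$. Initially, $\Psi(\bI,\bI)=2^d$.

We can also write $\Psi=\det(\bI+\bR^\top\bH^{-1}\bR)\sqrt{\det\bH/\det\bP}$. The first factor does not increase when $\bH$ increases. So replacing $\bH_{j-1}$ by $\bH_j$ multiplies $\Psi$ by at most $\sqrt{\det\bH_j/\det\bH_{j-1}}$.

Now consider a move $(\bz,t)$. Let $\bv=\bz/\norm{\bz}_2$ and $\theta=\bv^\top\bY\bv$. The move replaces $\bP$ by $\bP+(t^2-1)\bR\bv\bv^\top\bR^\top$. This multiplies $\det\bP$ by $t^2$ and $\det(\bP+\bH_j)$ by $1+(t^2-1)\theta$. Either $t=\frac12$ and $\theta\ge\frac56$, or $t=2$ and $\theta\le\frac16$. In both cases $\Psi$ is multiplied by
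\[
\frac{1+(t^2-1)\theta}{t}\le\frac34 .
\]
After $N$ moves, therefore, $1\le(3/4)^N\sqrt{\det\bH_T}$. So the algorithm terminates with $N=O(\log\det\bH_T)$. Each move takes $O(d)$ bits if the entries of $\bz$ are written in unary.
\end{proof}

\subsection{One Pass Sketch: \texorpdfstring{$O(d^{1/2-1/p})$}{Lewis} Distortion, \texorpdfstring{$O(d^2\log n)$}{Optimal} Space}

\begin{Theorem}\label{thm:sketch}
Let $\bA\in\Z^{n\times d}$ have entries of magnitude at most $\poly(n)$, and fix a rational $p>2$ or $p=\infty$. A deterministic one-pass algorithm computes a data structure $\cQ$ such that
\[
\text{for all }\bx\in\R^d,\qquad\norm{\bA\bx}_p\le\cQ(\bx)\le29\,d^{1/2-1/p}\norm{\bA\bx}_p .
\]
It uses $O(d^2\log n)$ bits, including working memory, and $\poly(d,\log n)$ time per row.
\end{Theorem}
\begin{proof}
Run Algorithm~\ref{alg:epochs}, and pass $\bH_j=2^{j-1}\bQ_j$ to Algorithm~\ref{alg:encode} at the end of epoch $j$. This is an increasing chain with $\bH_0=\bI$, because $\bQ_j\succeq\bQ_{j-1}/2$. By Lemma~\ref{lem:epochs}(a), $\det\bH_T\le2^{dT}n^{O(d)}=n^{O(d)}$. So $\cL$ has $O(d\log n)$ moves and takes $O(d^2\log n)$ bits.

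The data structure consists of $\cL$ and the pivots. On a query $\bx$, it forms $\by$ and returns
\[
\cQ(\bx)=\norm{\tilde h}_{p/2}^{1/2},\qquad\text{where }\tilde h_j=9\cdot2^{1-j}\,\by^\top\bP_j\by .
\]
Lemma~\ref{lem:encode} gives $h_j\le\tilde h_j\le81h_j$. The guarantee follows from Lemma~\ref{lem:embed}, since $\sqrt{810}<29$.

It remains to run the two algorithms in the stated space. Let $j(i)$ be the epoch of row $i$. Besides $\cL$, the pivots and counters, we store only the running sum
\[
\bG=\sum_i2^{j(i)-1}(nu_i)\,\ba_i\ba_i^\top
\]
and its value at the start of the current epoch. Since $2^T\le\poly(n)$, these are integer matrices with $O(\log n)$-bit entries. Let $\bF$ be $(\bB\bB^\top)^{-1}\bB$ padded with zero rows, where $\bB$ holds the pivots seen so far. Then $\bc_i=\bF\ba_i$ for every row seen so far, and during epoch $j$,
\[
\bQ=2^{1-j}(\bI+\bF\bG\bF^\top/n).
\]
The value $D$ is recovered in the same way from the older copy of $\bG$. Hence the pivot test, the stopping rule and each iteration of Algorithm~\ref{alg:encode} are computations of the kind in Lemma~\ref{lem:workspace}, on an input of $O(d^2\log n)$ bits. For finite $p$, write $p/2-1=\alpha/\beta$ with positive integers $\alpha,\beta$. Then $nu_i$ is the least integer $k\in[0,n]$ with $(k/n)^\beta\ge s_i^\alpha$, which we find by binary search using the same lemma. For $p=\infty$ one comparison suffices. The working memory is $O(d^2\log(d\log n))=O(d^2\log n)$ bits.
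\end{proof}

The space bound is optimal. The argument is the kernel counting behind the $\Omega(d^2)$ bound of \cite{WY22}.

\begin{Lemma}\label{lem:space-lb}
An algorithm that outputs, with probability at least $2/3$, an $\ell_p$ subspace sketch of finite distortion for integer matrices with entries bounded by $n$ uses $\Omega(d^2\log n)$ bits.
\end{Lemma}
\begin{proof}
Let $k=\lfloor d/2\rfloor$, and let $\bA$ be $[\bI_k\ \bX]$ padded with zero rows, for $\bX\in[n]^{k\times(d-k)}$. A valid sketch vanishes exactly on $\ker\bA$, which determines $\bX$. Some fixed choice of the coins succeeds on two thirds of these inputs. So there are at least $\frac23n^{k(d-k)}$ distinct memory states.
\end{proof}

\subsection{Trading Space for Distortion}

Offline, distortion $O(d^{(1-q/p)/2})$ is achievable with $d^{q/2+1}\poly\log n$ bits \cite{WY22}, and this space is nearly optimal \cite{LWW21}. The streaming versions in \cite{WY22} either take several passes, or take exponential time and lose a $\log n$ factor. Our weights avoid these costs. We use the merge-and-reduce sketch of \cite{WY22}, which is based on Lewis weight sampling \cite{CP15}. For fixed $q>2$, it computes an $\ell_q$ subspace sketch of constant distortion with probability $2/3$, in one pass, polynomial time and $d^{q/2+1}\poly\log n$ bits.

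\begin{Theorem}\label{thm:tradeoff}
Fix rationals $2<q<p<\infty$. A one-pass polynomial time algorithm using $d^{q/2+1}\poly\log n$ bits computes, with probability at least $2/3$, an $\ell_p$ subspace sketch with distortion $O(d^{\frac12(1-\frac qp)})$.
\end{Theorem}
\begin{proof}
Run Algorithm~\ref{alg:epochs} and put $w_i=u_i^{p/(p-2)}$. Then $s_i\le w_i^{2/p}$, and $\sum_{i\in I_j}w_i=O(d)$ by Lemma~\ref{lem:epochs}(b). Define $f=(f_0,\dots,f_T)$ by
\[
f_0=\norm{\by}_q,\qquad f_j^q=\sum_{i\in I_j}w_i^{1-q/p}|\ip{\ba_i,\bx}|^q\quad(j\ge1).
\]
For $j\ge1$, H\"older's inequality gives $f_j\le O(d^{1/q-1/p})\norm{\bA|_{I_j}\bx}_p$ and $g_j\le O(d^{1-2/q})f_j^2$. Similarly, $f_0\le d^{1/q-1/p}\norm{\bA\bx}_p$ and $\norm{\by}_2^2\le d^{1-2/q}f_0^2$. With \eqref{eq:young}, we get
\[
\norm{f}_p\le O(d^{1/q-1/p})\norm{\bA\bx}_p,\qquad\norm{h}_{p/2}\le O(d^{1-2/q})\norm{f}_p^2 .
\]
By Lemma~\ref{lem:epochs}(c), $|\ip{\ba_i,\bx}|^{p-q}\le w_i^{1-q/p}h_j^{(p-q)/2}$ for $i\in I_j$. Another application of H\"older's inequality yields
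\[
\norm{\bA\bx}_p^p\le\sum_{j=1}^Tf_j^qh_j^{(p-q)/2}\le\norm{f}_p^q\norm{h}_{p/2}^{(p-q)/2}\le O\bigl(d^{(1/2-1/q)(p-q)}\bigr)\norm{f}_p^p .
\]
So a multiple of $\norm{f}_p$ is a sketch whose distortion has exponent $(\frac12-\frac1q)(1-\frac qp)+\frac1q-\frac1p=\frac12(1-\frac qp)$.

The pivots determine $f_0$. To approximate $f_j$ within a constant factor, feed the rows $w_i^{1/q-1/p}\ba_i$ for $i\in I_j$ to the $\ell_q$ sketch. Each nonzero multiplier lies in $[1/\poly(n),1]$, and we round it to a power of $2$. The rows are then bounded integer vectors up to a common scale. Taking the median of $O(\log(2T))$ independent copies makes all $T$ epochs correct together with probability $2/3$.
\end{proof}

\section{Applications to Geometric Problems}

\subsection{Convex Hulls, Width, Linear Programs and Regression}

Each of the following appears in \cite{WY22} with $d\log n$ in place of $d$ in the approximation factor. The reductions are theirs.

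\begin{Corollary}
In the streaming model, an online coreset of $O(d\log n)$ rows gives an $O(\sqrt d)$-approximation to each of: the hull $\conv\{\pm\ba_i\}$; the width $\max_i\ip{\ba_i,\bx}-\min_i\ip{\ba_i,\bx}$ in every direction $\bx$; and the maximum of every linear function over $\{\bx:\norm{\bA\bx}_\infty\le1\}$. For $p$ as in Theorem~\ref{thm:sketch}, a summary of $O(d^2\log n)$ bits determines an $O(d^{1/2-1/p})$-approximate solution to $\ell_p$ regression.
\end{Corollary}
\begin{proof}
Use Theorem~\ref{thm:coreset} with $\gamma=4$. The support function of the hull is $\norm{\bA\bx}_\infty$. For width, keep $\ba_1$ and run the algorithm on the rows $\ba_i-\ba_1$. The width of any set containing $\ba_1$ is within a factor of $2$ of the maximum of $|\ip{\ba_i-\ba_1,\bx}|$ over that set. For linear programs, any point that satisfies the stored constraints becomes feasible when divided by $2\sqrt d$. For regression with target $\bb$, apply Theorem~\ref{thm:sketch} to $[\bA\ \bb]$ and minimize $\cQ(\bx,-1)$.
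\end{proof}

\subsection{Ellipsoidal Rounding}\label{sec:ellipsoid}

\subsubsection{Upper Bound}

By John's theorem, the coreset of Theorem~\ref{thm:coreset} has an ellipsoidal sketch with distortion $\sqrt d$, which can be computed up to a constant factor \cite{Kha96}. After scaling, this is an ellipsoidal sketch of $\bA$ with distortion $O(d)$. Together with the ellipsoid of \cite{WY22}, we obtain distortion $O(\min\{d,\sqrt{d\log n}\})$ in one pass and $\poly(d,\log n)$ bits. For $n\le2^{\poly(d)}$ this space is $\poly(d)$, and the next theorem gives a matching lower bound.

\subsubsection{Lower Bound}

\begin{Theorem}\label{thm:ellipsoid-lb}
Fix an integer $k\ge1$, and let $d$ be large enough. Let $n\ge d^{k+2}$, and let $1\le T\le d/2$ be an integer. Suppose that a one-pass algorithm with $d^k$ bits of space, on every $\bA\in\Z^{n\times d}$ with entries bounded by $2^Td$, outputs an ellipsoidal sketch of distortion $\Delta$ with probability at least $2/3$. Then
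\[
\Delta\ge\frac{\sqrt{dT}}{26(k+1)} .
\]
In particular, $\Delta=\Omega(\min\{d,\sqrt{d\log n}\})$ for entries bounded by $n$.
\end{Theorem}
\begin{proof}
Let $m\in(d/4,d/2]$ be a power of $2$. Set $K=100d^k$ and $\beta=2(k+1)\sqrt m$. For large $d$ we have $m^{k+2}\ge TK$. So Lemma~\ref{lem:code} provides disjoint sets $\cC_1,\dots,\cC_T\subseteq\{\pm1\}^m$ of size $K$, such that distinct vectors in their union have inner product at most $\beta$ in absolute value. Assume for contradiction that
\begin{equation}\label{eq:assume}
40\Delta^2\beta^2\le Tm^2 .
\end{equation}

\paragraph{The stream.}
An instance consists of a set $U_t\subseteq\cC_t$ and a vector $\bv_t\in\cC_t$ for each $t\in[T]$. In $\R^m\times\R^T\subseteq\R^d$, define rows and queries by
\[
\ba_t(\bw)=\Bigl(2^t\bw,\ -\sum_{s<t}2^{t-s}\ip{\bw,\bv_s}\be_s\Bigr),\qquad\bx_s=(2^{-s}\bv_s,\ \be_s).
\]
The rows have integer entries bounded by $2^Tm$, and
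\begin{equation}\label{eq:triangular}
\ip{\ba_t(\bw),\bx_s}=\begin{cases}0&\text{if }s<t,\\2^{t-s}\ip{\bw,\bv_s}&\text{if }s\ge t.\end{cases}
\end{equation}
The stream begins with the $d$ standard basis vectors, followed by blocks $1,\dots,T$. Block $t$ has one row for each $\bw\in\cC_t$. This row is $\ba_t(\bw)$ if $\bw\in U_t$, and zero otherwise. These are $d+TK\le n$ rows, and we pad with zero rows. Note that the first $t$ blocks do not depend on $\bv_t$.

\paragraph{A distribution on which most answers are small.}
Under the distribution $\mathcal D$, independently for each $t$, the vector $\bv_t$ is uniform in $\cC_t$ and $U_t$ is a uniform subset of $\cC_t\setminus\{\bv_t\}$. Then no $\bw\in U_t$ equals any $\bv_s$. For signs $\sigma\in\{\pm1\}^T$, put $\bx_\sigma=\sum_s\sigma_s\bx_s$. By \eqref{eq:triangular}, for $\bw\in U_t$,
\[
|\ip{\ba_t(\bw),\bx_\sigma}|\le\sum_{s\ge t}2^{t-s}\beta\le2\beta .
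\]
Also $\norm{\bx_\sigma}_\infty\le1$, so $\norm{\bA\bx_\sigma}_\infty\le2\beta$. If the output $\bM$ is correct, averaging over uniform signs gives
\[
\sum_{t=1}^T\bx_t^\top\bM\bx_t=\mathbb E_\sigma\bigl[\bx_\sigma^\top\bM\bx_\sigma\bigr]\le4\Delta^2\beta^2\le\frac{Tm^2}{10}.
\]
The terms on the left are nonnegative, so at most $T/10$ of them are at least $m^2$. For an instance from $\mathcal D$ and an independent uniform $t\in[T]$, we conclude that
\begin{equation}\label{eq:no}
\Pr\{\bx_t^\top\bM\bx_t\ge m^2\}\le\frac13+\frac1{10}=\frac{13}{30}.
\end{equation}

\paragraph{Reduction from \textsf{INDEX}.}
Alice and Bob use shared randomness to draw a uniform $t\in[T]$, and to draw $(U_s,\bv_s)$ for all $s\ne t$ as in $\mathcal D$. They identify $[K]$ with $\cC_t$. Alice's set is $U_t$ and Bob's index is $\bv_t$. Alice runs the algorithm through block $t$, which does not require $\bv_t$, and sends its memory state. Bob runs the remaining blocks, which do not require $U_t$. He answers that $\bv_t\in U_t$ exactly when $\bx_t^\top\bM\bx_t\ge m^2$.

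If $\bv_t\in U_t$, then $\norm{\bA\bx_t}_\infty\ge m$ by \eqref{eq:triangular}, so Bob is right with probability at least $2/3$. Conditioned on $\bv_t\notin U_t$, the instance has distribution $\mathcal D$ and is independent of $t$, which remains uniform. By \eqref{eq:no}, Bob is then right with probability at least $17/30$. The two cases are equally likely, so the protocol succeeds with probability at least $37/60>3/5$. It sends $d^k<K/50$ bits, contradicting Lemma~\ref{lem:index}.

Thus \eqref{eq:assume} fails, and
\[
\Delta>\frac{\sqrt{mT/40}}{2(k+1)}\ge\frac{\sqrt{dT}}{26(k+1)} .
\]
For the last claim, take $T=\lfloor\frac12\min\{d,\log_2n\}\rfloor$, so that $2^Td\le\sqrt n\,d\le n$.
\end{proof}

The same instances show that the dependence on the aspect ratio in \cite{MMO22} is optimal when $d^4\le\kappa\le2^d$. Here the aspect ratio of a body is its circumradius divided by its inradius.

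\begin{Corollary}
Let $\kappa\ge d^4$. A randomized one-pass algorithm with $\poly(d)$ bits of space, which outputs an ellipsoidal sketch whenever $\conv\{\pm\ba_i\}$ has aspect ratio at most $\kappa$, has distortion $\Omega(\min\{d,\sqrt{d\log\kappa}\})$.
\end{Corollary}
\begin{proof}
In every instance above, the hull contains $\pm\be_1,\dots,\pm\be_d$, so its inradius is at least $1/\sqrt d$. Its circumradius is at most $2^Td^{3/2}$. With $T=\lfloor\frac12\min\{d,\log_2\kappa\}\rfloor$, the aspect ratio is at most $2^Td^2\le\kappa$.
\end{proof}

\end{document}
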